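\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Problem}

\newcommand{\defproblem}[3]{\vspace{2mm}\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Task:} #3\end{minipage}}\vspace{2mm}}
\newcommand{\Colour}{\textsc{colour}}
\newcommand{\Match}{\textsc{match}}
\newcommand{\Round}{\textsc{round}}
\newcommand{\Bite}{\textsc{bite}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Maximal Matchings and List Colourings\\ in Almost Logarithmic Space}
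\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a maximal matching in an $n$-vertex graph with $\log n\cdot 2^{O(\sqrt{\log\log n})}=(\log n)^{1+o(1)}$ bits of work space. The same space suffices to find a proper colouring from any lists $L(v)$ with $|L(v)|>\deg(v)$, and hence a $(\Delta+1)$-colouring. For both problems, this improves the $O(\log^2 n)$ bound given by Luby's parallel algorithm of 1986.
\end{abstract}

\section{Introduction}
Matchings model sets of connections that can be served simultaneously. In a network switch, for example, each terminal takes part in at most one transfer per time step, and a scheduler should not leave a transfer waiting while both of its terminals are idle.

A matching \emph{covers} the vertices that lie on its edges, and it covers an edge if it covers at least one of its ends. It is \emph{maximal} if it covers every edge. We study the following search problem.

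\defproblem{\textsc{Maximal Matching}}{A graph $G=(V,E)$ on $n$ vertices.}{Output a maximal matching of $G$.}

The greedy algorithm solves this in linear time, but it stores one bit per vertex. Recomputing its choices is unlikely to be cheap, since the greedy matching is complete for the class CC, which contains NL \cite{MS}. Parallel algorithms do much better \cite{KW,II,ABI,Luby86}. In particular, Luby \cite{Luby86} placed the maximal independent set problem in NC$^2$. Maximal matching and $(\Delta+1)$-colouring both reduce to that problem, so they can be solved in $O(\log^2n)$ space \cite{Borodin}. Smaller bounds are known for graphs of small maximum degree \cite{BRS}, and for approximating a maximum matching in sparse graphs \cite{DKM}. To our knowledge, it has remained open whether the exponent $2$ can be lowered on general graphs, for either problem.

We lower it to $1+o(1)$. Space is measured on the work tape of a deterministic Turing machine with a read-only input tape and a write-only output tape.

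\begin{theorem}\label{thm:main}
\textsc{Maximal Matching} can be solved deterministically in $\log n\cdot 2^{O(\sqrt{\log\log n})}$ space.
\end{theorem}

The parallel algorithms run for $\Theta(\log n)$ rounds, and a recursive simulation pays $\Theta(\log n)$ bits per round for two separate reasons. It keeps the name of a vertex while it evaluates the previous round, and it keeps the seed that replaces the random bits of the round. Both costs have to be reduced.

Our starting point is the logspace algorithm of Bodlaender, Groenland and Jacob \cite{BGJ} for deciding \textsc{List Colouring} on trees. Their algorithm does not hold a colour during an expensive recursive call. It holds the position of that colour in a short list, which is defined implicitly and is recomputed when needed. The permitted list sizes grow doubly exponentially, and the bits held during a call are paid for by the progress of the call. We apply this idea to neighbours as well as to colours. On trees, the lists are short because a vertex has few large subtrees. General graphs have no such structure. Most of our work goes into producing short lists, from a short seed, in such a way that solving the short instance removes almost all of the long one.

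Several other ingredients come from parallel and distributed computing. Splitting vertices and colours into corresponding groups, with some vertices left for later, is used for colouring in the congested clique \cite{CFGUZ,CDP,CCDM}. Czumaj et al.\ \cite{CLMMOS} compute matchings separately on the parts of a random vertex partition. Our rounding procedure is a version of the R\"odl nibble \cite{Rodl}, with an equalising step of the kind used in \cite{MR}. Ghaffari \cite{Ghaffari} evaluates a randomised maximal independent set algorithm with few recursive calls, but not from an almost logarithmic seed. The recently announced equality $\mathrm{L}=\mathrm{BPL}$ \cite{OpenAI} concerns machines that read each random bit once, whereas recomputing a round reads its bits again. We do not use that result.

The method also applies to list colouring, where it is simpler. We assume that colours have $O(\log n)$ bits.

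\begin{theorem}\label{thm:colour}
Given an $n$-vertex graph and lists with $|L(v)|>\deg(v)$ for all $v$, a proper colouring from the lists can be found deterministically in $\log n\cdot 2^{O(\sqrt{\log\log n})}$ space.
\end{theorem}

Applying Theorem \ref{thm:colour} to a graph and to its line graph, and taking the vertices covered by the matching of Theorem \ref{thm:main}, gives the following.

\begin{corollary}
In the same space, one can find a $(\Delta+1)$-colouring, a $(2\Delta-1)$-edge-colouring and a vertex cover of at most twice the minimum size, in any graph of maximum degree $\Delta\ge1$.
\end{corollary}

These bounds fall short of logarithmic space, and the algorithms as described do not run in polynomial time. We also obtain no improvement for maximal independent sets in general graphs.

Section \ref{sec:prelim} sets up the model of computation. Section \ref{sec:warmup} introduces the recursion and proves Theorem \ref{thm:colour}. Section \ref{sec:proof} adds the two steps needed for matchings and proves Theorem \ref{thm:main}. Open problems are collected in Section \ref{sec:concl}, and two standard proofs are in the appendix.

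\section{Preliminaries}\label{sec:prelim}
We write $\log$ for $\log_2$. Graphs are simple. Throughout, $n$ is the number of vertices of the original input, and we assume that it exceeds a suitable constant. All hidden constants are absolute. A \emph{fractional matching} assigns weights $x_e\ge0$ to the edges, so that the weights at each vertex sum to at most $1$.

\subsection{Local procedures}
Vertices and colours have \emph{names}, which are bit strings. Within one graph, all vertex names have the same length, and so do all colour names. The name of an edge consists of the names of its ends, in increasing order. The neighbours of each vertex are ordered, and the position of $u$ among the neighbours of $v$ is the \emph{port} of $uv$ at $v$.

Our machines have a work tape, a read-only \emph{seed}, and a \emph{register} holding the name of a \emph{current vertex} $v$. \emph{Local access} to a graph consists of two queries.
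\begin{itemize}
\item \texttt{deg} returns $\deg(v)$.
\item \texttt{move}$(p)$ overwrites the register with the neighbour $u$ at port $p$, and returns the port of $uv$ at $u$.
\end{itemize}
A move can therefore be undone by remembering a single port, as with the rotation maps in \cite{Reingold}. If the graph has lists, further queries return $|L(v)|$ and the $j$th bit of the $i$th colour of $L(v)$. If it has weights, a query returns the weight at port $p$ as a fraction. A matching is presented by a query that returns the port of the matching edge at $v$. A partial colouring is presented by a query that returns the position in $L(v)$ of the colour of $v$. Both return $0$ if there is none. Queries other than \texttt{move} leave the register as they found it.

A \emph{local procedure} is a deterministic machine that answers queries about an output object by making queries about an input object. The output depends only on the input and the seed, and probabilities refer to a uniformly random seed. The procedure may read the register. While it works, it may change the register by \texttt{move} queries, or by appending or removing a suffix. Its \emph{cost} is the length of its seed plus the largest number of bits on its work tape. The register and the space needed to answer the input queries are not counted.

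\begin{observation}\label{obs:compose}
Suppose that $P_1,\dots,P_m$ are local procedures with separate seeds, where $P_t$ queries a common input and the output of $P_{t-1}$. Then together they form a local procedure whose cost is the sum of their costs.
\end{observation}

Indeed, at any moment each $P_t$ is working on at most one query. Each stage also has to record which stage it is and where its seed starts. In our applications this takes $O(\log\log n)$ bits, which all the bounds below absorb.

\subsection{Hash functions and expanders}
The next two lemmas are standard, and are proved in Appendix \ref{app:a}.

\begin{lemma}\label{lem:hash}
Let $N$ be a power of two and let $q=N^4$. There is a family of functions $h$ from names of a fixed length at most $N$ to $\{0,\dots,q-1\}$ with the following properties.
\begin{enumerate}[(i)]
\item A function is described by a seed $(z,a)$ of $O(\log N)$ bits. It can be evaluated in $O(\log N)$ space by reading the name one bit at a time.
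\item Let $S$ be a set of at most $N$ names. With probability at least $1-1/N$, the part $z$ is \emph{good} for $S$, meaning that over the choice of $a$, the values of $h$ on $S$ are uniform and $4$-wise independent.
\end{enumerate}
\end{lemma}

We use the lemma to choose uniformly among $m\le q$ options, for $m$ a power of two, by taking $h\bmod m$. To \emph{select an object with probability $p$}, we test whether its hash value is less than $\lfloor pq\rfloor$. In each analysis, $S$ consists of the vertices, edges or colours next to a fixed vertex or edge, and we condition on $z$ being good. This adds at most $1/N$ to an upper bound on a probability, and multiplies a lower bound by $1-1/N$.

\begin{lemma}[see \cite{AGHP,HLW}]\label{lem:expander}
Let $\beta\ge1$ and let $Q\ge2$ be a power of two. There is a non-empty set $\Gamma\subseteq\F_2^\beta$ with $|\Gamma|\le Q^2$, which can be enumerated in $O(\beta+\log Q)$ space, such that all $U,Z\subseteq\F_2^\beta$ with $(Z+\Gamma)\cap U=\emptyset$ satisfy
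\[
|U|\,|Z|\le(\beta/Q)^2\,4^\beta .
\]
\end{lemma}

\section{Warm up: implicit lists and a colouring algorithm}\label{sec:warmup}

\subsection{Positions in shorter lists}
The following lemma is the mechanism of \cite{BGJ} in our setting. A procedure that runs on $G'$ only handles positions in the short lists of $G'$. The long positions are recomputed when it makes a query, and are erased when the query has been answered.

\begin{lemma}\label{lem:implicit}
Let $G$ be given by local access, with all degrees and list sizes at most $N$. Let $G'$ arise by deleting some vertices, edges and list entries. Suppose that $w$ bits suffice to test whether a given port, or a given position in the list of the current vertex, is retained. Then $w+O(\log N)$ bits suffice to provide local access to $G'$, and to translate ports and positions between $G$ and $G'$.
\end{lemma}
\begin{proof}
To translate position $i$ in $G'$, run through the positions in $G$ and count the retained ones until the count reaches $i$. The reverse translation, the degree and the list size are obtained by the same count. To read a bit of a colour, translate its position and query $G$. To move, translate the port, move in $G$, and translate the returned port at the new current vertex.
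\end{proof}

\subsection{Brackets and the recursive analysis}
Put
\[
\lambda=2^{\lceil\sqrt{\log\log n}\,\rceil},\qquad r_0=2^\lambda,\qquad r_{k}=r_{k-1}^{\lambda}\quad(k\ge1),
\]
so that $\log r_k=\lambda^{k+1}$. These numbers play the role of the brackets in \cite{BGJ}. A procedure of \emph{level $k$} works on lists of size $r_k^{O(1)}$ and reduces the unsolved part of its instance by a factor of at least $r_k$. It does so in $O(\lambda)$ passes. Each pass shortens the lists and calls procedures of level $k-1$. A pass therefore pays for $O(\log r_k)$ bits once, rather than in each of the $\Theta(\log r_{k-1})$ rounds that it replaces.

Let $k^*$ be the least integer with $r_{k^*}>n$.

\begin{lemma}\label{lem:rec}
Suppose that
\begin{equation}\label{eq:rec}
w_0=O(\lambda^2)\qquad\text{and}\qquad w_k=O\bigl(\lambda\,(w_{k-1}+\log r_k)\bigr)\quad(k\ge1).
\end{equation}
Then $w_{k^*}\le\log n\cdot2^{O(\sqrt{\log\log n})}$.
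\end{lemma}
\begin{proof}
By induction, $w_k\le C^{k+1}\lambda^{k+2}$ for some constant $C$. Since $r_{k^*-1}\le n$, we have $\lambda^{k^*}\le\log n$, and hence $k^*\le\sqrt{\log\log n}$. Thus $w_{k^*}\le C^{k^*+1}\lambda^2\log n$.
\end{proof}

All names that we use have $O(\log r_{k^*})=O(\lambda\log n)$ bits, which is less than $r_0$. A position within a name therefore takes at most $\lambda$ bits. In particular, names at adjacent vertices can be compared or hashed one bit at a time, by moving back and forth. Unless stated otherwise, a procedure of level $k$ takes its hash functions from Lemma \ref{lem:hash} with $N=r_k^{100}$, with a separate seed for each.

\subsection{Shortening the lists}\label{subsec:split}
An \emph{instance} is a graph with lists such that $|L(v)|>\deg(v)$ for all $v$. Given a proper partial colouring, delete the coloured vertices and remove their colours from the lists of their neighbours. The result is again an instance, which we call the \emph{residual instance}.

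Let $k\ge1$ and $r=r_{k-1}$, and consider an instance whose lists have size at most $r_k^5=r^{5\lambda}$. The \emph{class} of $v$ is $c(v)=\lfloor\log_r|L(v)|\rfloor$. Fix an integer $t$, and call $v$ \emph{active} if $c(v)\equiv t\pmod 9$. For a class $c$, put $m_c=r^{\max(c-3,0)}$.

Take a hash function $h$ on vertices and a hash function $h'$ on colours. An active vertex $v$ of class $c$ belongs to the \emph{group} $h(v)\bmod m_c$, and receives the short list
\[
L'(v)=\{\gamma\in L(v): h'(\gamma)\equiv h(v)\pmod{m_c}\}.
\]
It \emph{rests} if the leading $\log r$ bits of $h(v)$ are zero. This has probability $1/r$, independently of its group. Two adjacent active vertices are \emph{rivals} if they have the same class and the same group, and neither rests. An active vertex $v$ is \emph{admitted} if it does not rest and the following hold.
\begin{enumerate}[(a)]
\item $|L'(v)|$ exceeds the number of rivals of $v$, and $|L'(v)|\le r^5$.
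\item There is no $\gamma\in L'(v)$ and active neighbour $u$ with $c(u)>c(v)$ and $h'(\gamma)\equiv h(u)\pmod{m_{c(u)}}$.
\end{enumerate}
Let $J$ consist of the admitted vertices, the edges between admitted rivals, and the lists $L'$. By (a), this is an instance with lists of size at most $r^5$.

\begin{lemma}\label{lem:split}
Every proper partial colouring of $J$ is proper in the original instance. Each active vertex is admitted with probability at least $1-12/r$.
\end{lemma}
\begin{proof}
Let $u$ and $v$ be admitted and adjacent, but not rivals. If they have the same class, then they are in different groups, so their short lists are disjoint. If they have different classes, then their short lists are disjoint by (b). This proves the first statement.

Now let $v$ be active of class $c$. It rests with probability $1/r$. Condition on $h(v)$, and put $\mu=|L(v)|/m_c<r^4$. The size of $L'(v)$ is a sum of pairwise independent indicators, with mean $\mu$. By Markov's inequality, it exceeds $r^5$ with probability at most $1/r$.

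If $c\le3$, then $L'(v)=L(v)$ and the first half of (a) holds. Otherwise $\mu\ge r^3$. The number of rivals is also a sum of pairwise independent indicators, and its mean is at most $(1-1/r)\mu$. Both sums have variance at most $\mu$. By Chebyshev's inequality, each of the events
\[
|L'(v)|\le\bigl(1-\tfrac1{2r}\bigr)\mu\qquad\text{and}\qquad \#\text{rivals}\ge\bigl(1-\tfrac1{2r}\bigr)\mu
\]
has probability at most $4r^2/\mu\le4/r$.

For (b), note that $v$ has fewer than $r^{c+1}$ neighbours. An active neighbour $u$ of higher class has $c(u)\ge c+9$, so $m_{c(u)}\ge r^{c+6}$. Moreover, $h(u)$ is uniform given $h(v)$ and $h'$. The expected number of pairs $(\gamma,u)$ that violate (b) is therefore at most $\mu\, r^{c+1}/r^{c+6}\le1/r$.

These bounds sum to $11/r$. The conditioning in Lemma \ref{lem:hash} adds at most $2/N\le1/r$.
\end{proof}

\subsection{The colouring algorithm}
\begin{proposition}\label{prop:colour}
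There are local procedures $\Colour_k$, with costs satisfying \eqref{eq:rec}, that do the following. Given an instance with lists of size at most $r_k^5$, the procedure $\Colour_k$ outputs a proper partial colouring. Each vertex is left uncoloured with probability at most $1/r_k$.
\end{proposition}
\begin{proof}
The procedure is a sequence of passes with separate seeds. Each pass extends the partial colouring produced by the previous one. By comparing colours bit by bit, it can test with $O(\log r_k)$ bits whether a port or a list entry belongs to the residual instance. Lemma \ref{lem:implicit} then gives it local access to that instance, to which all degrees and lists below refer.

For $k=0$, a pass is the random trial of Luby \cite{Luby93}. Let $\ell_v$ be the power of two with $2|L(v)|\le\ell_v<4|L(v)|$. The vertex $v$ hashes its name to a uniform index in $\{1,\dots,\ell_v\}$. If the index is at most $|L(v)|$, then $v$ proposes the colour at that position, and it takes the colour unless a neighbour proposes it too. By pairwise independence, $v$ is coloured with probability at least
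\[
\frac1{\ell_v}\Bigl(|L(v)|-\sum_{u\sim v}\frac{|L(u)|}{\ell_u}\Bigr)\ge\frac{|L(v)|}{2\ell_v}\ge\frac18,
\]
up to the factor $1-1/N$. So $O(\lambda)$ passes suffice, and each has cost $O(\lambda)$.

For $k\ge1$, put $r=r_{k-1}$ and make $63\lambda$ passes. Pass $t$ builds the instance $J$ of Section \ref{subsec:split} from the residual instance, and applies $\Colour_{k-1}$ to it. Conditionally on the earlier passes, an active vertex stays uncoloured with probability at most $13/r\le r^{-1/2}$, by Lemma \ref{lem:split}.

The class of a vertex never increases, so it changes at most $5\lambda$ times. Divide the passes into $7\lambda$ runs of nine. In a run during which its class is constant, an uncoloured vertex is active once. A vertex that is never coloured has therefore been active at least $2\lambda$ times. This has probability at most $r^{-\lambda}=1/r_k$.

Membership of $J$ is tested by a constant number of nested loops over ports and positions, with $O(\log r_k)$ bits. By Lemma \ref{lem:implicit}, we can run $\Colour_{k-1}$ on $J$ and translate its answers. A pass thus has cost $w_{k-1}+O(\log r_k)$, and Observation \ref{obs:compose} gives \eqref{eq:rec}.
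\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colour}]
Keep the first $\deg(v)+1$ colours of each list. Queries to this instance can be answered from the input tape in $O(\log n)$ space. The expected number of vertices left uncoloured by $\Colour_{k^*}$ is at most $n/r_{k^*}<1$, so some seed colours every vertex. We try the seeds in turn, query each vertex, and output the colouring for the first seed that succeeds. Lemma \ref{lem:rec} bounds the space.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
For matchings, it is not enough to sample a few edges at each vertex and recurse. With a short seed, we cannot rule out that a maximal matching of the sample leaves many other edges uncovered. We get around this in two steps.
\begin{itemize}
\item We replace each vertex by many copies, and attach each edge to a few copies of its ends using an expander. The resulting graph has small degrees. \emph{Every} nearly maximal matching in it gives a fractional matching that nearly saturates an end of almost every original edge.
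\item We round this fractional matching with almost no loss. The rounding is itself recursive. It runs independently on the parts of a vertex partition, and corrects the marginals of the recursive calls by enumerating their seeds.
\end{itemize}
Section \ref{subsec:bite} gives the base case. We describe the rounding in Section \ref{subsec:round} and the copies in Section \ref{subsec:copies}. They are combined in Section \ref{subsec:alg}.

\subsection{A single bite}\label{subsec:bite}
\begin{lemma}\label{lem:bite}
There is a local procedure \Bite{} of cost $O(\lambda)$ that does the following. Given a fractional matching $x$ whose denominators, like the degrees of the graph, are at most $r_0^{30}$, it outputs a matching that contains each edge $e$ with probability at least $x_e/16$.
\end{lemma}
\begin{proof}
Select each edge $e$ with probability $x_e/4$, and output the selected edges that meet no other selected edge. Given that $e$ is selected, the expected number of other selected edges meeting it is at most $1/2$. For $x_e>0$, the edge is therefore output with probability at least $(1-1/N)(x_e/4-1/q)/2\ge x_e/16$.
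\end{proof}

\subsection{Rounding fractional matchings}\label{subsec:round}
\begin{proposition}\label{prop:round}
There are local procedures $\Round_k$, with costs satisfying \eqref{eq:rec}, that do the following. Let $x$ be a fractional matching with $x_e\le r_k^{-20}$ for all $e$, and suppose that all degrees and denominators are at most $r_{k+1}^{30}$. Then $\Round_k$ outputs a matching that contains each edge $e$ with probability at least $(1-1/r_k)x_e$.
\end{proposition}
\begin{proof}
We use induction on $k$. The \emph{inner procedure} is $\Round_{k-1}$ if $k\ge1$, and \Bite{} if $k=0$. It outputs each edge with probability at least $1-\rho$ times its weight, where $\rho=1/r_{k-1}$ or $\rho=15/16$, respectively. Put
\[
\eps=1/r_k,\qquad \eta=\eps^2,\qquad \kappa=\eps^{-8},\qquad d_0=\eps^{-20},\qquad d_{t+1}=\lceil(1+\eta)\rho d_t\rceil .
\]
Let $T$ be least with $\rho^T\le\eps^2$. Then $T=O(\lambda)$, and $\rho^T\ge\eps^3$ because $\rho\ge\eps$. For $t\le T$, it follows that $\eps^{-17}\le d_t\le d_0$ and $d_t\le(1+2\eta)^t\rho^td_0$.

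\emph{The initial sample.} Select each edge $e$ with probability $(1-\eta)d_0x_e$, using Lemma \ref{lem:hash} with $N=r_{k+1}^{100}$. Then discard all edges at vertices that have more than $d_0$ selected edges. Call the result $G_0$. Given that $e$ is selected, the number of other selected edges at one of its ends has mean and variance at most $(1-\eta)d_0$. It reaches $d_0$ with probability at most $1/(\eta^2d_0)\le\eta$. Hence
\begin{equation}\label{eq:sample}
\Pr[e\in G_0]\ge(1-O(\eta))\,d_0x_e .
\end{equation}

\emph{The passes.} Pass $t$, for $0\le t<T$, starts from a graph $G_t$ of maximum degree at most $d_t$. It adds edges of $G_t$ to the output and defines $G_{t+1}$, as follows.
\begin{enumerate}
\item Hash the vertices into $\kappa$ groups, and let $d'=\lceil(1+\eta)d_t/\kappa\rceil$. Take the edges of $G_t$ that lie inside groups, and discard all edges at vertices that have more than $d'$ of them. Call the result $F$, and give each of its edges weight $1/d'$. Since $r_k^9\le d'\le r_k^{20}$, this is a valid input for the inner procedure.
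\item Let $s$ be the seed length of the inner procedure, padded so that $2^s\ge r_k^{30}$. Let $M(\sigma)$ be its output on $F$ with seed $\sigma$. Each $e\in F$ lies in $M(\sigma)$ for at least $(1-\rho)2^s/d'$ seeds. Let $M'(\sigma)$ consist of the edges $e$ for which $\sigma$ is among the \emph{first} $\lfloor(1-\rho)2^s/d'\rfloor$ seeds with $e\in M(\sigma)$.
\item Each vertex $v$ is covered by $M'(\sigma)$ for at most $(1-\rho)2^s$ seeds. Say that $\sigma$ \emph{keeps} $v$ if it is among the first $\rho2^s$ seeds for which $v$ is not covered by $M'(\sigma)$. Note that $\rho2^s$ is an integer.
\item Choose $4$-wise independent uniform seeds $\sigma_1,\dots,\sigma_\kappa$, as values of a random polynomial of degree at most three over $\F_{2^s}$. For each group $g$, output the edges of $M'(\sigma_g)$ inside $g$, and keep the vertices of $g$ that $\sigma_g$ keeps.
\item Take the edges of $G_t$ between kept vertices, and discard all edges at vertices that have more than $d_{t+1}$ of them. The result is $G_{t+1}$.
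\end{enumerate}
The groups are disjoint, and a kept vertex is not covered in this pass. So the edges output by all passes form a matching.

\begin{claim}\label{claim:pass}
Condition on the earlier passes, and let $e=uv$ be an edge of $G_t$. Then $e$ is output in pass $t$ with probability at least $(1-O(\eta))(1-\rho)/d_t$, and it belongs to $G_{t+1}$ with probability at least $(1-O(\eta))\rho^2$.
\end{claim}
\begin{proof}
The ends of $e$ are in the same group with probability $1/\kappa$. Given their groups, the number of other neighbours of $u$ in the group of $u$ has mean and variance at most $d_t/\kappa$. It reaches $d'$ with probability at most $\kappa/(\eta^2d_t)\le\eta$, and the same holds at $v$. Thus $e\in F$ with probability at least $(1-O(\eta))/\kappa$. In that case, it is output with probability
\[
2^{-s}\lfloor(1-\rho)2^s/d'\rfloor\ge(1-O(\eta))(1-\rho)\kappa/d_t .
\]
This gives the first bound.

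For the second bound, fix a partition in which $u$ and $v$ are in different groups. Then both are kept with probability exactly $\rho^2$. Condition on the seeds of these two groups. Let $n_g$ be the number of neighbours of $u$ in group $g$, and put
\[
\Sigma_u=\sum_gn_g^2,\qquad y=\eta\rho d_t/2 .
\]
The seeds of the other groups are still uniform and pairwise independent. So the number of kept neighbours of $u$ in those groups has mean at most $\rho d_t$ and variance at most $\Sigma_u$. It exceeds $\rho d_t+y$ with probability at most $\Sigma_u/y^2$. The groups of $u$ and $v$ contain at most $\sqrt{2\Sigma_u}$ further neighbours, which is at most $y$ unless $2\Sigma_u/y^2>1$. In either case, $u$ has more than $d_{t+1}$ kept neighbours with probability at most $3\Sigma_u/y^2$.

Define $\Sigma_v$ in the same way. Averaging over the partition, and apart from the factor $1-1/N$, we obtain
\[
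\Pr[e\in G_{t+1}]\ge\rho^2\Bigl(1-\frac1\kappa-\frac{3\,\E[\Sigma_u+\Sigma_v]}{y^2}\Bigr).
\]
By pairwise independence of the groups, $\E\,\Sigma_u\le d_t+d_t^2/\kappa\le2d_t^2/\kappa$, and likewise for $v$. The last term in the brackets is therefore at most $48/(\eta^2\rho^2\kappa)\le48\eta$.
\end{proof}

An edge is output in at most one pass. By \eqref{eq:sample} and Claim \ref{claim:pass}, the probability that $e$ is output is at least
\[
(1-O(\eta T))\,d_0x_e\sum_{t=0}^{T-1}\rho^{2t}\,\frac{1-\rho}{\rho^td_0}
=(1-O(\eta T))(1-\rho^T)\,x_e\ge(1-\eps)x_e .
\]
The last step uses $T=O(\lambda)$ and $\eps\le2^{-\lambda}$.

It remains to bound the cost. By Lemma \ref{lem:implicit}, access to $G_0$ costs $O(\log r_{k+1})=O(\lambda\log r_k)$, and this is paid only once. Each pass presents $G_{t+1}$ and the matching so far by tests on the ports of $G_0$. Its seed has $O(s)$ bits. Steps 2 and 3 are carried out by counting seeds in a constant number of nested loops, with the inner procedure called from the innermost loop. If the inner procedure has cost $w$, then a pass has cost $O(w+\log r_k)$. There are $O(\lambda)$ passes, so Observation \ref{obs:compose} gives \eqref{eq:rec}.
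\end{proof}

\subsection{Copies of a vertex}\label{subsec:copies}
Theorem \ref{thm:main} will follow from the next statement.

\begin{proposition}\label{prop:match}
There are local procedures $\Match_k$ that do the following. Given a graph $G$ of maximum degree at most $r_k^{30}$, the procedure $\Match_k$ outputs a matching that leaves at most $r_k^{-30}|E(G)|$ edges uncovered in expectation. The sums of the costs of $\Match_k$ and $\Round_k$ satisfy \eqref{eq:rec}.
\end{proposition}

In this subsection we assume that $k\ge1$ and that $\Match_{k-1}$ exists, and we describe one pass of $\Match_k$. Put $r=r_{k-1}$, and let $G$ have maximum degree at most $r^{30\lambda}$. The \emph{class} $c(v)$ of a vertex is the larger of $26$ and $\lfloor\log_r\deg(v)\rfloor$, with $c(v)=26$ if $v$ is isolated. The class of an edge is $c(uv)=\max(c(u),c(v))$, and its \emph{potential} is $r^{c(uv)}$. Let $\Phi$ be the total potential of the edges. Each edge at $u$ has class at least $c(u)$, so
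\begin{equation}\label{eq:phi}
\sum_u\deg(u)\,r^{c(u)}\le2\Phi .
\end{equation}

There are four types of pass. A \emph{low pass} treats the edges of class $26$. They form a graph of maximum degree less than $r^{27}$, to which we apply $\Match_{k-1}$ directly. A \emph{high pass} of type $i\in\{0,1,2\}$ treats all classes $c>26$ with $c\equiv i\pmod3$, as follows.

For each treated class $c$, put $b_c=r^{c-1}$, and identify $\{0,\dots,b_c-1\}$ with $\F_2^\beta$, where $\beta=\log b_c\le r$. Let $\Gamma_c$ be given by Lemma \ref{lem:expander} with $Q=r^3$. Thus $|\Gamma_c|\le r^6$ and $\beta/Q\le r^{-2}$. We define a graph $H_c$ whose vertices are the \emph{copies} $(u,j)$, for $u\in V(G)$ and $0\le j<b_c$.

Let $u$ be an end of an edge $e$ of class $c$, and let $p$ be the port of $e$ at $u$. Call $u$ \emph{light} for class $c$ if $\deg(u)\le b_c$, and \emph{heavy} otherwise. Put
\[
S(u,e)=\begin{cases}\{p-1\}&\text{if $u$ is light,}\\ \bigl((p-1)\bmod b_c\bigr)+\Gamma_c&\text{if $u$ is heavy,}\end{cases}
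\]
where the last sum is taken in $\F_2^\beta$. For every edge $e=uv$ of class $c$, the graph $H_c$ has all edges from $\{u\}\times S(u,e)$ to $\{v\}\times S(v,e)$. We say that these at most $r^{12}$ edges \emph{lie over} $e$.

An end $u$ of an edge of class $c$ has $\deg(u)<r^2b_c$. So a copy of $u$ is used by at most $r^2|\Gamma_c|\le r^8$ edges of $G$, and $H_c$ has maximum degree at most $r^{14}$. Apply $\Match_{k-1}$ to $H_c$, with the same seed for all treated classes, and call the result $M_c$. For an edge $e$ of class $c$, put
\[
x_e=\Bigl(1-\frac1r\Bigr)\cdot\frac{\#\{\text{edges of $M_c$ over $e$}\}}{b_c},
\]
and put $x_e=0$ if $e$ is not treated. The pass outputs the result of $\Round_{k-1}$ on $x$, with a separate seed.

\begin{lemma}\label{lem:valid}
The weights $x$ form a valid input for $\Round_{k-1}$.
\end{lemma}
\begin{proof}
At most $r^6$ edges of $M_c$ lie over $e$, and $b_c\ge r^{26}$. Hence $x_e\le r^{-20}$. The denominators are at most $rb_c\le r_k^{30}$.

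Consider a vertex $u$ that has a treated edge, and let $c$ be the least class of such an edge. The edges of class $c$ contribute at most $1-1/r$ to the weight at $u$, since $u$ has $b_c$ copies. Any other treated class $c'$ at $u$ has $c'\ge c+3$. As $\deg(u)<r^{c+1}$, the vertex $u$ is light for $c'$. So each of its edges of class $c'$ has weight at most $1/b_{c'}\le r^{-c-2}$, and all such edges together contribute at most $1/r$.
\end{proof}

\begin{lemma}\label{lem:pass}
In a pass of any type, the treated edges that are left uncovered have expected total potential at most $7\Phi/r$.
\end{lemma}
\begin{proof}
For a low pass, this follows from the guarantee of $\Match_{k-1}$. Consider a high pass. For a treated class $c$, call a vertex \emph{full} if fewer than $b_c/r$ of its copies are left uncovered by $M_c$. Call an edge $e$ of class $c$ \emph{blocked} at its end $u$ if $M_c$ covers all of $\{u\}\times S(u,e)$. The edges over $e$ form a complete bipartite graph. So if $M_c$ covers all of them, then $e$ is blocked at one of its ends. Every treated edge therefore falls into at least one of four cases.

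\begin{enumerate}
\item \emph{Some edge over $e$ is not covered by $M_c$.} Suppose that $G$ has $N_c$ edges of class $c$. The expected number of them in this case is at most $r^{-30}|E(H_c)|\le r^{-18}N_c$. Their expected potential, summed over the treated classes, is at most $\Phi/r$.

\item \emph{The edge $e$ is blocked at a full vertex $u$.} The weight of $x$ at $u$ is at least $(1-1/r)^2$. By Proposition \ref{prop:round}, the output covers $u$ with probability at least $(1-1/r)^3\ge1-3/r$, conditionally on $x$. The uncovered edges in this case have expected potential at most $3\Phi/r$.

\item \emph{The edge $e$ is blocked at a heavy vertex $u$ that is not full.} Let $U$ be the set of indices of uncovered copies of $u$, so that $|U|\ge b_c/r$. Let $Z$ be the set of all $z$ for which $z+\Gamma_c$ avoids $U$. Lemma \ref{lem:expander} gives $|Z|\le b_c/r^3$. The number of edges of class $c$ blocked at $u$ is thus at most
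\[
|Z|\,\lceil\deg(u)/b_c\rceil\le2\deg(u)/r^3 .
\]
Since $u$ is heavy, $c(u)\in\{c-1,c\}$. In particular, $u$ is heavy for only one treated class, and these edges have potential at most $2\deg(u)r^{c(u)}/r^2$. By \eqref{eq:phi}, the total in this case is at most $4\Phi/r^2\le\Phi/r$.

\item \emph{The edge $e$ is blocked at a light vertex $u$.} The only copy of $u$ used by $e$ is used by no other edge, so some edge of $M_c$ lies over $e$. The other end $v$ of $e$ has class $c$, and hence degree at least $r^c$. Since $v$ has $b_c$ copies, at most $b_c\le\deg(v)/r$ of its edges are in this case. By \eqref{eq:phi}, the total potential is at most $2\Phi/r$.
\end{enumerate}
The four bounds sum to $7\Phi/r$.
\end{proof}

\subsection{The matching algorithm}\label{subsec:alg}
\begin{proof}[Proof of Proposition \ref{prop:match}]
The procedure is a sequence of passes with separate seeds. Each pass works on the \emph{residual graph}, which consists of the edges not yet covered, and adds its output to the matching. The matching so far is presented by ports of the input graph. Lemma \ref{lem:implicit} gives access to the residual graph with $O(\log r_k)$ bits.

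For $k=0$, a pass applies \Bite{} to the fractional matching $x_{uv}=1/\max(\deg u,\deg v)$ of the residual graph. An output edge $uv$ covers at least $1/x_{uv}$ edges, and each edge is covered by at most two output edges. In expectation, a pass therefore covers at least a $1/32$ fraction of the residual edges. So $O(\lambda)$ passes suffice, and each has cost $O(\lambda)$.

For $k\ge1$, put $r=r_{k-1}$. We make $120\lambda$ runs, each consisting of one pass of each of the four types. Classes and potentials always refer to the current residual graph, so they never increase. Condition on the state at the start of a run, and let $\Phi$ be its potential. An edge that survives the run has either dropped to a lower class, or has had the same class throughout. Edges of the first kind end with total potential at most $\Phi/r$. An edge of the second kind was treated and left uncovered in one of the four passes. By Lemma \ref{lem:pass}, the expected potential after the run is at most
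\[
\Phi/r+4\cdot7\Phi/r\le r^{-1/2}\Phi .
\]
The initial potential is at most $r^{30\lambda}|E(G)|$, and every uncovered edge has potential at least $1$. The expected number of uncovered edges at the end is thus at most
\[
r^{-60\lambda}r^{30\lambda}|E(G)|=r_k^{-30}|E(G)| .
\]

To bound the cost, we explain how a pass gives local access to $H_c$. The name of $(u,j)$ is the name of $u$ followed by $j$. To answer a query, we transfer $j$ from the register to the work tape, which leaves $u$ as the current vertex. The neighbours of $(u,j)$ correspond to the pairs $(e,j')$ for which $e=uv$ has class $c$, $j\in S(u,e)$ and $j'\in S(v,e)$. We order these pairs by the port of $e$ and then by $j'$. Counting them, as in Lemma \ref{lem:implicit}, answers \texttt{deg} and \texttt{move} with $O(\log r_k)$ bits. Finally, we append the appropriate index to the register. Each level lengthens the names by $O(\log r_k)$ bits, so they have $O(\log r_{k^*})$ bits throughout, as assumed earlier.

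To compute $x_e$, we loop over the copies of an end of $e$ and query $M_c$ at each. The cost of a pass is therefore the cost of $\Match_{k-1}$, plus that of $\Round_{k-1}$, plus $O(\log r_k)$. There are $O(\lambda)$ passes. Together with Proposition \ref{prop:round}, this gives \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The input graph has maximum degree less than $r_{k^*}$, and queries to it can be answered in $O(\log n)$ space. For every seed, $\Match_{k^*}$ outputs a matching. The expected number of uncovered edges is at most $n^2r_{k^*}^{-30}<1$, so for some seed the matching is maximal. We try the seeds in turn, test maximality by querying both ends of every edge, and output the first maximal matching found. The register takes $O(\lambda\log n)$ bits, and Lemma \ref{lem:rec} bounds the remaining space.
\end{proof}

\section{Conclusion}\label{sec:concl}
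We used implicit lists to replace many rounds of a parallel algorithm by one call on an instance with short lists. This reduces both the stack and the seed to $(\log n)^{1+o(1)}$ bits.

The remaining factor $2^{O(\sqrt{\log\log n})}$ arises because each level of the recursion loses a constant factor. The algorithm for trees in \cite{BGJ} has no such loss, and it is natural to ask for the same here.

\begin{question}
Can a maximal matching, or a $(\Delta+1)$-colouring, be found deterministically in $O(\log n)$ space?
\end{question}

Both of our proofs use the fact that different groups of vertices can be handled independently. For colouring, the groups receive disjoint sets of colours. For matching, they use disjoint sets of vertices. Independent sets found in different groups may be joined by edges, and we do not see how to combine them.

\begin{question}
Is there an $\eps>0$ such that a maximal independent set can be found deterministically in $O(\log^{2-\eps}n)$ space?
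\end{question}

\appendix
\section{Proofs for Section \ref{sec:prelim}}\label{app:a}

\subsection{Proof of Lemma \ref{lem:hash}}
Identify $\{0,\dots,q-1\}$ with the field $\F_q$. An irreducible polynomial defining this field can be found by exhaustive search in $O(\log q)$ space. The seed consists of $z\in\F_q$ and $a=(a_0,\dots,a_3)\in\F_q^4$. For a name $y=y_0y_1\dots$, put
\[
f(y)=\sum_iy_iz^i,\qquad h(y)=\sum_{j=0}^3a_jf(y)^j .
\]
Horner's rule evaluates these in $O(\log q)$ space. Two different names have the same value of $f$ for at most $N$ choices of $z$. So $f$ is injective on $S$ except with probability at most $N^2\cdot N/q=1/N$. When it is injective, the values of $h$ on $S$ are values of a random polynomial of degree at most three at distinct points. They are therefore uniform and $4$-wise independent.

\subsection{Proof of Lemma \ref{lem:expander}}
We use the powering construction of \cite{AGHP}. View $\F_Q$ as a space of bit vectors with the standard inner product. For $y,z\in\F_Q$, let $g_{y,z}\in\F_2^\beta$ have $i$th coordinate $\langle y^i,z\rangle$, for $0\le i<\beta$. Let $\Gamma$ be the set of these vectors. It can be enumerated in $O(\beta+\log Q)$ space by looping over $y$ and $z$.

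For non-zero $a\in\F_2^\beta$, we have $\langle a,g_{y,z}\rangle=\langle\sum_ia_iy^i,z\rangle$. This bit is unbiased over $z$, unless $y$ is one of the fewer than $\beta$ roots of $\sum_ia_iy^i$. The average of $(-1)^{\langle a,g_{y,z}\rangle}$ therefore has absolute value at most $\beta/Q$.

These averages are the eigenvalues, on the non-constant characters, of the symmetric matrix $P$ of the random walk on $\F_2^\beta$ that adds $g_{y,z}$ for uniform $y$ and $z$. Split the indicator vectors $\mathbf 1_Z$ and $\mathbf 1_U$ into their constant parts and the parts orthogonal to the constants. If $(Z+\Gamma)\cap U=\emptyset$, this gives
\[
0=\mathbf 1_Z^{\mathsf T}P\,\mathbf 1_U\ge\frac{|Z|\,|U|}{2^\beta}-\frac\beta Q\sqrt{|Z|\,|U|},
\]
which rearranges to the stated bound.

\end{document}
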